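\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}

\title[A honeycomb inequality at every density]{A honeycomb inequality at every density and extremal Robin eigenvalues in a container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that regular hexagons with rounded corners have the least average perimeter among planar packings by sets of unit area, at every density between that of the densest disc packing and one. This removes the convexity assumption from a theorem of Fejes T\'oth and Heppes, and contains Hales' honeycomb theorem as an endpoint. We also determine the asymptotic behaviour of the smallest possible $k^{\rm th}$ Robin eigenvalue of a domain confined to a container and subject to an area constraint.
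\end{abstract}

\maketitle

\section{Introduction}

Consider a family of disjoint planar sets of unit area which cover a proportion $\delta$ of the plane. How small can their average perimeter be? This is the ground state problem for a two-dimensional foam with liquid fraction $1-\delta$. For $\delta\leq\pi/\sqrt{12}$ the sets can all be discs, and by Thue's theorem this is impossible for larger $\delta$. The natural candidate is then the honeycomb with the corners of each hexagon rounded off by equal circular arcs. Its cells have perimeter
\[
 \PP(\delta)=\frac{2}{\sqrt\delta}\left(12^{1/4}-\sqrt{(2\sqrt3-\pi)(1-\delta)}\right),\qquad \frac{\pi}{\sqrt{12}}\leq\delta\leq1 .
\]
We extend $\PP$ continuously by setting $\PP(\delta)=2\sqrt\pi$ for smaller $\delta$.

In 1963 Fejes T\'oth and Heppes~\cite{fthe} proved that rounded hexagons are optimal among \emph{convex} cells; see also~\cite{ft}. Convexity is a serious restriction, since a cell may shorten its boundary by bulging into a neighbour. For $\delta=1$ it was removed by Hales~\cite{hales} in his proof of the honeycomb conjecture. The closest result we know for intermediate densities is the theorem of Bucur and Fragal\`a on Cheeger clusters~\cite{bf2}, which followed the convex case in~\cite{bfvv}. It yields the expected bound for the \emph{largest} perimeter at the single density
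\[
 \delta_*=\frac{2\sqrt\pi}{\sqrt\pi+12^{1/4}}\approx0.9756 .
\]
Existence and regularity for clusters with a liquid phase have recently been studied in~\cite{well}. To our knowledge, the problem for the average perimeter has remained open for every $\delta\in(\pi/\sqrt{12},1)$.

This question is connected with the work of Freitas and Kennedy~\cite{frke} on the eigenvalues $\lambda_k(U,\alpha)$ of the Laplacian on $U$ with the Robin condition $\partial_n f+\alpha f=0$, $\alpha>0$. Their results rest on the observation that the first eigenvalue of a cell of small size $a$ is of order $\alpha/a$, whereas the second is of order $1/a^{2}$. When $\alpha\ll k^{1/2}$, an extremal union of rectangles therefore splits into $k$ cells, each contributing roughly $\alpha$ times its ratio of perimeter to area. If the cells have to fit inside a container, this mechanism turns eigenvalue minimisation into a packing problem of the above kind. We shall use this separation of scales for the eigenvalue problem, and treat the packing problem by deducing an inequality of P\'olya type from a description of extremal sets.

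Our main result holds for the class of domains in P\'olya's theorem~\cite{poly}: a \emph{tiling domain} is a bounded domain whose congruent copies partition the plane up to a null set. We write $|E|$ for area and $P(E)$ for distributional perimeter.

\begin{thmx}[Optimality of rounded hexagons]\label{thm:A}
Let $\Omega$ be a tiling domain, let $E_1,\dots,E_n$ be disjoint measurable subsets of $\Omega$ with $|E_i|\leq1$, and put $\delta=\sum|E_i|/|\Omega|$. Then
\[
 \sum_{i=1}^nP(E_i)\geq\PP(\delta)\sum_{i=1}^n|E_i| .
\]
\end{thmx}

The sets need not be convex or connected. The constant is optimal for every $\delta$, as one sees by taking $\Omega$ to be a regular hexagon of area $1/\delta$. Applying the theorem to the parts of the sets lying in the square $Q_R=(-R/2,R/2)^2$, which adds at most $4R$ to their total perimeter, answers the opening question.

\begin{corx}[Packings of the plane]\label{cor:B}
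Let $E_1,E_2,\dots\subset\R^2$ be disjoint sets of area at most one such that $R^{-2}\sum|E_i\cap Q_R|\to\delta$ as $R\to\infty$. Then
\[
 \liminf_{R\to\infty}R^{-2}\sum_iP(E_i;Q_R)\geq\delta\,\PP(\delta).
\]
\end{corx}

For the spectral problem, given a container $\Omega$ and $A>0$, we set
\[
 \Lambda_k(\Omega,A,\alpha)=\inf\{\lambda_k(U,\alpha):\ U\subset\Omega\text{ open and Lipschitz},\ |U|\leq A\}.
\]

\begin{thmx}[Extremal eigenvalues in a container]\label{thm:C}
Let $\Omega\subset\R^2$ be bounded and open with $|\partial\Omega|=0$, and put $\delta=\min\{A/|\Omega|,\delta_*\}$. If $0<\alpha_k=o(k^{1/2})$, then
\[
 \lim_{k\to\infty}\frac{\Lambda_k(\Omega,A,\alpha_k)}{\alpha_k\,k^{1/2}}=\frac{\PP(\delta)}{(\delta|\Omega|)^{1/2}} .
\]
\end{thmx}

There are thus three regimes. Up to $A/|\Omega|=\pi/\sqrt{12}$ the limit is that of $k$ equal discs, in agreement with the conjecture made in~\cite{anfrke} for the problem without a container. It is then given by rounded hexagons, and beyond $\delta_*$ additional area brings no gain to leading order. The last value was found in~\cite{bf1,bf2} for the largest first eigenvalue of $k$ disjoint cells. Here $U$ is not assumed to have $k$ components. We make no claim about uniqueness in either theorem.

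Several ingredients come from earlier work. The regularity arguments are adapted from~\cite{car,bf2}, and the inner parallel curve is taken from~\cite{bf2}. Truncated areas between edges and chords, the reflection of concave edges and the merging of small cells all appear in~\cite{hales}, although we do not use Hales' inequality. The main new step is to maximise a functional for which, of two neighbouring cells, the one with the smaller corner radius always bulges into the other. This gives a sign to the two sums which measure the failure of convexity.

Section~\ref{sec:notation} introduces the functional, Section~\ref{sec:structure} describes its maximisers, and Section~\ref{sec:void} estimates the area they leave uncovered. Theorems~\ref{thm:A} and~\ref{thm:C} are proved in Sections~\ref{sec:A} and~\ref{sec:C}, respectively. The Appendix contains the elementary inequality for curves on which both proofs depend.

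\section{Notation and basic properties of rounded hexagons}\label{sec:notation}

We shall use the constants
\[
 t=2\sqrt3,\qquad d=t-\pi=0.32250\ldots,\qquad \beta=\frac{\pi}{18}-\frac d3\approx0.06703,
\]
and, for integers $N\geq1$,
\[
 a_N=\frac\pi3-\beta N=2d-(N-6)\beta .
\]
Fix $\rho\in(0,1)$ and put $u=1-\rho$ and $\omega=\rho/u$. The regular hexagon of inradius one has area $t$. Rounding its corners with radius $\rho$ gives a set with area and perimeter
\[
 A_0=t-d\rho^2,\qquad P_0=2\tau,\qquad\text{where }\tau=\pi+du .
\]
We write $h=P_0/A_0$. Direct computation gives
\begin{equation}\label{eq:model}
 A_0-\tau=d\rho u,\qquad A_0+\omega(A_0-\tau)=t,\qquad h\sqrt{A_0}=\PP(A_0/t).
\end{equation}
Moreover $\rho P_0-A_0=\pi\rho^2-tu^2$, so that $\rho h\geq1$ exactly when $A_0/t\leq\delta_*$.

We work with two functions $\phi(A,P)$, each accompanied by a number $\nu\in[u,1]$.

\smallskip
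\emph{Case I.} Here $\nu=1$. Given $\varepsilon>0$, let $\chi$ be a concave nondecreasing $C^1$ function with $\chi(A)=(1+\tau/A_0)A$ for $A\leq A_0$ and $\chi\leq A_0+\tau+\varepsilon$ everywhere. Set
\[
 \phi(A,P)=A+\omega(\chi(A)-P).
\]

\emph{Case II.} Here $\rho h\geq1$, $\nu=1-1/h$, and we put $\mu=\omega\nu h-1=(\rho h-1)/u\geq0$. Let $G\leq\omega\tau$ be a concave nondecreasing $C^1$ function on $\R$ with $G(0)=0$. Set
\[
 \phi(A,P)=A-\omega\nu P+G(hA-P).
\]

We abbreviate $\phi(|E|,P(E))$ to $\phi(E)$ and define
\[
 p=\partial_A\phi>0,\qquad\gamma=-\partial_P\phi>0,\qquad r=\gamma/p .
\]

\begin{lemma}\label{lem:phi}
Let $r_0=\rho/2$ in Case I and $r_0=1/h$ in Case II.
\begin{enumerate}
\item $r$ is a nonincreasing function of $p$, and $r\geq r_0$.
\item If $\phi(E)>0$, then $|E|>r_0P(E)$, and hence $|E|>4\pi r_0^2$.
\item If $\phi(F)\leq\phi(E)$, then $P(E)\leq P(F)+r_0^{-1}(|E|-|F|)_+$.
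\item If $E$ is the union of finitely many sets $F_j$ with disjoint closures, then $\phi(E)\leq\sum\phi(F_j)_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Case I we have $r=\omega/p$ and $p\leq1+2\omega$, since $\tau\leq A_0$. In Case II we have $r=(1+\mu/p)/h$. This proves (1). Thus $\phi$ vanishes at the origin, increases with $A$, decreases strictly with $P$, and does not increase in the direction $(r_0,1)$. This gives (3) and, with the isoperimetric inequality, (2). Finally, $\chi$ and $G$ are subadditive on $[0,\infty)$, and in Case II discarding any $F_j$ with $P(F_j)\geq h|F_j|$ does not decrease $\phi(E)$. This proves (4).
\end{proof}

\section{Existence and structure of extremal packings}\label{sec:structure}

Let $Q$ be a square. A \emph{packing} is a finite family of subsets of $Q$ of finite perimeter, called \emph{cells}, which are disjoint up to null sets. We maximise $\sum\phi(E_i)$ over all packings, the number of cells being free. Cells with $\phi\leq0$ may be discarded, after which Lemma~\ref{lem:phi}(2) bounds their number and their perimeters. A maximiser therefore exists, by compactness in $BV$ and lower semicontinuity of the perimeter. We denote by $p_i,\gamma_i,r_i$ the values of $p,\gamma,r$ at $E_i$.

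\begin{proposition}\label{prop:structure}
There is a maximiser $E_1,\dots,E_n$ with all $\phi(E_i)>0$ and the following properties.
\begin{enumerate}
\item Each cell is a Jordan domain of class $C^1$.
\item The part of $\partial E_i$ which touches other cells or $\partial Q$ consists of finitely many disjoint closed arcs, possibly points, called \emph{edges}. Each edge is shared with one other cell or with one side of $Q$.
\item The remaining \emph{free} arcs of $\partial E_i$ have curvature $1/r_i$. An edge of positive length shared with $E_j$ has curvature $(p_i-p_j)/(\gamma_i+\gamma_j)$. Curvature is counted as positive where $E_i$ is convex.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Take any maximiser and any bounded set $F$ of finite perimeter. Maximality and Lemma~\ref{lem:phi}(3) give $P(E_j)\leq P(E_j\setminus F)+r_0^{-1}|E_j\cap F|$. Since $P(F\setminus E_j)+P(E_j\setminus F)\leq P(F)+P(E_j)$, it follows that
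\[
 P(F\setminus E_j)\leq P(F)+r_0^{-1}|F\cap E_j| .
\]
Also $P(F\cap Q)\leq P(F)$. Replacing $E_i$ by $(F\cap Q)\setminus\bigcup_{j\neq i}E_j$ and using Lemma~\ref{lem:phi}(3) again, we obtain
\[
 P(E_i)\leq P(F)+r_0^{-1}|E_i\triangle F| .
\]
A bounded planar set satisfying such an inequality for all $F$ is, up to a null set, an open set with $C^1$ boundary~\cite[Theorems 26.3 and 28.1]{maggi}.

2. By Lemma~\ref{lem:phi}(4) we may replace the cells by their components and discard those with $\phi\leq0$. Suppose that a cell now has a hole. Translate the hole, together with the cells inside it, until it first touches another boundary component of that cell. The area is unchanged. Either the perimeter has dropped, contradicting maximality, or we have a maximiser in which a cell has density zero at a boundary point, contradicting Step 1. This proves (1).

3. The first variation along the free part of $\partial E_i$ gives $p_i=\gamma_i\kappa$, where $\kappa$ is the curvature. Along an arc shared with $E_j$ it gives $p_i-\gamma_i\kappa=p_j+\gamma_j\kappa$. This proves (3).

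4. As the boundaries are $C^1$, no point lies on three of the curves $\partial E_i$, $\partial Q$, and no cell reaches a corner of $Q$. Near a contact point the two curves are graphs $f_1\leq f_2$. By Step 3, $f_2-f_1$ is strictly convex wherever it is positive, so its zero set is connected. Compactness now gives (2).
\end{proof}

We fix such a maximiser, which we may assume to be nonempty, and call it \emph{extremal}.

Let $E$ be one of its cells, with area $A$, perimeter $P$, radius $r$ and outer normal $\mathbf n$. Its \emph{inner curve} $\Gamma$ is the image of the positively oriented boundary under $x\mapsto x-r\mathbf n(x)$; it may cross itself. Free arcs collapse to points. An edge $e$ of length $s_e$ and curvature $\kappa$ becomes a circular arc or segment of length $\ell_e=s_e(1-r\kappa)$ with the same turning angle $\vartheta_e=\kappa s_e$. Here $1-r\kappa>0$ by Proposition~\ref{prop:structure}(3). By Steiner's formulae, the length and signed area of $\Gamma$ are
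\begin{equation}\label{eq:steiner}
 L=P-2\pi r,\qquad S=A-rP+\pi r^2 .
\end{equation}
The signed area between the image of $e$ and its chord is
\[
 x_e=\ell_e^2\,\frac{\vartheta_e-\sin\vartheta_e}{2\vartheta_e^2},
\]
which is read as zero if $\vartheta_e=0$. Let $[x]_c$ denote the point of $[-c,c]$ nearest to $x$. We put
\[
 T=\sum_e[x_e]_{\nu^2},\qquad\Phi=\sum_e\vartheta_e,\qquad\bar r=\min\{r,1+u/2\}.
\]
The free arcs of $E$ have total angle $2\pi-\Phi$.

\begin{lemma}\label{lem:signs}
We have $\sum_i\Phi_i=0$, $\ \sum_i\bar r_i\Phi_i\leq0$ and $\ \sum_iT_i\leq0$.
\end{lemma}

\begin{proof}
Straight edges contribute nothing. A curved edge has turning angle $\vartheta>0$ seen from some $E_i$, and $-\vartheta$ seen from its neighbour $E_j$. Then $p_i>p_j$, so $r_i\leq r_j$ by Lemma~\ref{lem:phi}(1). Moreover, the corresponding inner arc of $E_i$ is shorter than that of $E_j$. The contributions of this edge to the three sums are thus zero, nonpositive and nonpositive, respectively.
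\end{proof}

\section{An estimate on the uncovered area}\label{sec:void}

\begin{proposition}\label{prop:void}
Let $V=|Q|-\sum|E_i|$. There are positive integers $N_i$ such that $E_i$ has at most $N_i$ edges, $\sum N_i\leq6n$, and
\[
 V\geq\rho\sum_{i=1}^n\left(a_{N_i}\bar r_i-d\rho\right).
\]
\end{proposition}

\begin{proof}
We use a power diagram, a classical device for packings of unequal discs; see~\cite{aur}. Since the discs determined by the free arcs might overlap in the plane, we construct it on an auxiliary surface.

1. Reflection in the sides of $Q$ produces four copies of the packing on a flat torus. There the uncovered set is bounded by free arcs meeting in cusps. Take its closure and cut it at every edge which is a single point. Along each free arc, glue an abstract circular sector with the same radius and angle, or a whole disc if the arc is a circle touching nothing. The two radii meeting at a cusp are collinear, so the result is a flat surface whose boundary consists of radii.

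Let $\Sigma$ be the double of this surface across its boundary. It is closed, possibly disconnected, and flat away from the centres $o_j$ of the sectors. The doubled sectors are metric discs $D_j$ about the $o_j$, with radii $\varrho_j$ and disjoint interiors. Their complement has area $8V$. The cone angles at the centres arising from $E_i$ add up to $8(2\pi-\Phi_i)$.

2. Put $f(x)=\min_j(\operatorname{dist}(x,o_j)^2-\varrho_j^2)$. Call a shortest path from $o_j$ to $x$ \emph{optimal} if the minimum is attained at $j$. Such a path meets no other centre $o_l$, since otherwise $\operatorname{dist}(x,o_j)\geq\operatorname{dist}(x,o_l)+\varrho_j$ and $l$ would give a smaller value. Optimal paths are therefore straight. Unfolding the finitely many optimal paths to a point other than a centre shows that, in Euclidean coordinates near this point, $f(x)-|x|^2$ is the minimum of finitely many affine functions.

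Along an optimal path with arclength $s$, the function $f-s^2+\varrho_j^2$ is thus concave. It is nonpositive and vanishes at both ends, so it vanishes identically. Hence initial parts of optimal paths are optimal. Consequently $\Sigma$ is divided into polygons $K_j\supset D_j$, star-shaped about $o_j$, with all angles less than $\pi$.

3. The exterior angles of $K_j$ add up to the cone angle at $o_j$, so $K_j$ has at least one vertex. The construction is invariant under the reflections of the torus and under the involution of the double. No vertex is fixed by the involution, because its fixed points are either interior to a disc or points of tangency of exactly two discs. Each free arc in $Q$ therefore accounts for a positive multiple of eight vertices. Let $8N_i$ be the total number arising from $E_i$. Then $N_i$ is at least the number of free arcs, and so at least the number of edges, of $E_i$.

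At least three angles meet at each vertex of the diagram, so the mean exterior angle is at least $\pi/3$. By Lemma~\ref{lem:signs} the exterior angles add up to $16\pi n$. Hence $\sum N_i\leq6n$.

4. Suppose that a side of $K_j$ subtends the angle $2y$ at $o_j$. It crosses the bisector of this angle outside the interior of $D_j$. The triangle it spans with $o_j$ thus has area at least $\varrho_j^2\tan y$, of which at least $\varrho_j^2\psi(y)$ lies outside $D_j$, where $\psi(y)=\tan y-y$.

With $\xi=\tan y$ we have $\psi=\int_0^\xi s^2(1+s^2)^{-1}ds\geq\xi^3/(3+3\xi^2)$. This implies $2\psi\psi''\geq(\psi')^2$, so $\sqrt\psi$ is convex. Its tangent at $\pi/6$, where $\psi=d/6$, gives $2\sqrt{\psi d/6}\geq y/3-\beta$. If $o_j$ arises from $E_i$, we obtain
\[
 \varrho_j^2\psi(y)\geq\bar r_i^{\,2}\psi(y)\geq\rho\bar r_i\Big(\frac y3-\beta\Big)-\frac{d\rho^2}{6}.
\]
Summing over all sides and dividing by eight yields
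\[
 V\geq\sum_i\Big[\rho\bar r_i\Big(\frac{2\pi-\Phi_i}{6}-\beta N_i\Big)-\frac{d\rho^2N_i}{6}\Big].
\]
The result follows from $\sum\bar r_i\Phi_i\leq0$ and $\sum N_i\leq6n$.
\end{proof}

\section{Optimality of rounded hexagons: Proof of Theorem~\ref{thm:A}}\label{sec:A}

To each cell of the extremal packing, with $N=N_i$, we assign the quantity
\[
 W=T+ua_N\bar r-w_N,\qquad w_N=u\Big[d\rho-\Big(\beta+\frac u{20}\Big)(N-6)\Big].
\]
Lemma~\ref{lem:signs} and Proposition~\ref{prop:void} give $\sum W_i\leq V/\omega$, that is,
\begin{equation}\label{eq:sum}
 \sum_i\left(|E_i|+\omega W_i\right)\leq|Q| .
\end{equation}
It remains to compare $\phi$ with $A+\omega W$ one cell at a time.

\subsection{Large cells}
The following lemma applies in both Cases I and II. When a cell is dilated, its radius and inner curve are dilated with it, and $N$ is unchanged.

\begin{lemma}\label{lem:large}
Suppose that a cell, or a dilate of one, satisfies $r\geq1-\nu$ and $A-A_0\geq(1-\nu)(P-P_0)$. Then
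\[
 W\geq d\rho u-\nu(P-P_0).
\]
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:core} to the curve $u^{-1}\Gamma$, with $M=\nu/u$ and $v=(1-r)/u$. In the notation used there, $uz=P-2\pi$, $u\Delta=P-P_0$ and $\bar r=1-u\bar v$. By~\eqref{eq:steiner} we also have $u^2I=P^2/(4\pi)-A$. Since $A_0-P_0=-\pi-du^2$,
\[
 A-A_0-(1-\nu)(P-P_0)=u^2\Big(\frac{z^2}{4\pi}+d+M\Delta-I\Big).
\]
The hypothesis of the proposition therefore holds. Its conclusion reads $T+u^2b+\nu(P-P_0)\geq0$, and $T+u^2b=W-d\rho u$.
\end{proof}

In Case I it follows that $\phi\leq A+\omega W+\omega\varepsilon$ whenever $A\geq A_0$.

\subsection{Small cells}

\begin{lemma}\label{lem:small}
In Case I, a cell with $A<A_0$ satisfies $\phi\leq A+\omega W$, unless it touches $\partial Q$ and has $P<2\pi/5$. In that event $\phi\leq A+\omega W+\omega$.
\end{lemma}

\begin{proof}
Such a cell has the largest possible value of $p$. It is therefore convex by Proposition~\ref{prop:structure}(3), and all $x_e\geq0$. Moreover $\phi=p(A-rP)>0$, so
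\begin{equation}\label{eq:rsmall}
 \frac\rho2\leq r<\frac AP\leq\Big(\frac{A}{4\pi}\Big)^{1/2}\leq\frac P{4\pi}.
\end{equation}
Put $\theta=(A/A_0)^{1/2}$ and dilate the cell by $1/\theta$. The new radius is less than one, and the new value $T'$ of $T$ satisfies $\theta^2T'\leq T$. Lemma~\ref{lem:large}, multiplied by $\theta^2$, gives
\[
 T+\theta(P+ua_Nr)-\theta^2w_N\geq\theta^2(A_0+\tau)=\chi(A).
\]
Hence
\begin{equation}\label{eq:bracket}
 W+P-\chi(A)\geq(1-\theta)\big[P+ua_Nr-(1+\theta)w_N\big].
\end{equation}
The bracket increases with $N$, because $r<1$. For $N=6$ it exceeds $2\pi\rho-2d\rho u>0$ by~\eqref{eq:rsmall}. For $N\leq5$ we have $a_N>0$ and
\[
 w_N\leq u\big[d(1-u)+5\beta+u/4\big]<0.6 .
\]
The right-hand side of~\eqref{eq:bracket} is then always greater than $-1$, and it is positive if $P\geq2\pi/5$.

Finally, suppose that $N\leq5$ and that the cell does not touch $\partial Q$. Merging it with its neighbour across an edge $e$ would increase $\sum\phi(E_i)$ by at least $\omega(2s_e-\chi(A))$, since $\chi$ is nondecreasing. Thus $s_e\leq\chi(A)/2\leq A$. By convexity the free arcs have total length at most $2\pi r$. Therefore
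\[
 P\leq5A+2\pi r\leq\frac{5P^2}{4\pi}+\frac P2 ,
\]
which gives $P\geq2\pi/5$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:A}}
Let $Q$ have side $R$. The exceptional cells in Lemma~\ref{lem:small} lie within distance one of $\partial Q$ and have area at least $\pi\rho^2$. By~\eqref{eq:sum}, the extremal packing in Case I, and hence every packing, satisfies
\[
 \sum\phi(E_i)\leq R^2+\frac{4\omega R}{\pi\rho^2}+\frac{\omega\varepsilon R^2}{A_0}.
\]
For $A\leq A_0$ we have $\phi(A,P)=tA/A_0+\omega(hA-P)$ by~\eqref{eq:model}, whatever the value of $\varepsilon$.

Now take disjoint sets $E_i$ of finite perimeter and area at most $A_0$ in a tiling domain $\Omega$. Reproduce them in each of the $(1+o(1))R^2/|\Omega|$ tiles contained in $Q$. Letting $\varepsilon\to0$ and $R\to\infty$, we find
\[
 \frac t{A_0}\sum|E_i|+\omega\sum\big(h|E_i|-P(E_i)\big)\leq|\Omega| .
\]
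If the sets cover a proportion $\delta\geq A_0/t$ of $\Omega$, this implies $\sum P(E_i)\geq h\sum|E_i|$. After rescaling so that the areas are at most one, the constant becomes $h\sqrt{A_0}=\PP(A_0/t)$.

For $\pi/\sqrt{12}<\delta<1$ we choose $\rho$ so that $A_0/t=\delta$, and for $\delta=1$ we let $\rho\to0$. For $\delta\leq\pi/\sqrt{12}$ the theorem follows from the isoperimetric inequality. \qed

\section{Eigenvalues in a container: Proof of Theorem~\ref{thm:C}}\label{sec:C}

We first bound the number of disjoint sets with a small ratio of perimeter to area, and then show that this number controls the eigenvalue counting function.

\subsection{Counting disjoint sets}

\begin{lemma}\label{lem:count}
Suppose that $\rho h\geq1$. If $F_1,\dots,F_m$ are disjoint subsets of a square $Q$ with $P(F_j)<h|F_j|$, then
\[
 (t+\mu A_0)\,m\leq|Q|+\mu\sum|F_j| .
\]
\end{lemma}

\begin{proof}
In Case II choose $G$ with $G(h|F_j|-P(F_j))=\omega\tau$ for all $j$. Then $\phi(F_j)\geq\omega\tau-\mu|F_j|$, and $\omega\tau=t+\mu A_0$ by~\eqref{eq:model}. By Lemma~\ref{lem:phi}, each cell of the extremal packing has $r\geq1/h$ and $A>P/h$. Lemma~\ref{lem:large} thus gives $W\geq\tau-\nu P$, whence $\phi\leq A+\omega W$. By~\eqref{eq:sum} and maximality, $\sum\phi(F_j)\leq|Q|$.
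\end{proof}

\subsection{From eigenvalues to disjoint sets}
The next lemma expresses the separation of scales of~\cite{frke} for arbitrary domains. Partitioning the range of a family of test functions is an idea familiar from higher-order Cheeger inequalities~\cite{lot}.

For a bounded Lipschitz open set $U$, an open square $Q$ and $\epsilon,h_1>0$, define
\[
 q_Q(f)=\frac1\epsilon\int_{U\cap Q}|\nabla f|^2+\int_{\partial U\cap Q}f^2-h_1\int_{U\cap Q}f^2,\qquad f\in C^\infty(\R^2).
\]

\begin{lemma}\label{lem:spectral}
Given $m$, $R$ and $h_2>h_1>0$, the following holds for all sufficiently small $\epsilon$, uniformly in $U$. If $Q$ has side $R$ and $q_Q$ is negative definite on a space of dimension $m$, then $U\cap Q$ contains $m$ disjoint sets $F_j$ with $P(F_j;Q)<h_2|F_j|$.
\end{lemma}

\begin{proof}
Constants $C$ depend only on $m,R,h_1$. Let $\mathbf f=(f_1,\dots,f_m)$ be a basis of the space which is orthonormal in $L^2(U\cap Q)$. The function $|\mathbf f|^2\mathbf 1_U$ has norm at most $C$ in $BV(Q)$, and hence in $L^2(Q)$. Therefore $\int_{U\cap Q}|\mathbf f|^2|\nabla\mathbf f|\leq C\epsilon^{1/2}$.

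Put $\eta=\epsilon^{1/6}$ and divide $\R^m$ into cubes of side $\eta^2$. Let $C_j$ be the open cubes at distance at least $\eta$ from the origin, with centres $\xi_j$, and let $F_j=U\cap Q\cap\mathbf f^{-1}(C_j)$. Only finitely many $F_j$ are nonempty, and $|\mathbf f-\xi_j|\leq C\eta|\mathbf f|$ on $\overline{F_j}$. By the coarea formula and averaging, we may translate the grid so that
\[
 \sum_j|\xi_j|^2\,\mathcal H^1(\partial F_j\cap U\cap Q)\leq C\eta^{-2}\int_{U\cap Q}|\mathbf f|^2|\nabla\mathbf f|\leq C\eta ,
\]
and so that the preimage of its faces has zero area and meets $\partial U$ in zero length. For every unit vector $c\in\R^m$ it follows that
\[
 \sum_j(c\cdot\xi_j)^2P(F_j;Q)\leq h_1+C\eta,\qquad\sum_j(c\cdot\xi_j)^2|F_j|\geq1-C\eta .
\]
For small $\eta$ the form $\sum_j(c\cdot\xi_j)^2\big(P(F_j;Q)-h_2|F_j|\big)$ is thus negative definite on $\R^m$. At least $m$ of its coefficients must then be negative.
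\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:C}}
Fix $\theta\in(0,1)$. For large $k$, the set $\Omega$ contains $k$ regular hexagons of area $\theta^2|\Omega|/k$ with disjoint closures. In each, place a rounded hexagon or a disc covering the proportion $\delta$. Using their indicator functions as test functions gives
\[
 \Lambda_k\leq\alpha_k\theta^{-1}\PP(\delta)\big(k/(\delta|\Omega|)\big)^{1/2}.
\]

For the lower bound, first let $\delta>\pi/\sqrt{12}$. Choose $\rho$ with $A_0/t=\delta$, so that $\rho h\geq1$, and fix $0<h_1<h_2<h$. Dilate $\Omega$ and an admissible set $U$ by $s=\theta(tk/|\Omega|)^{1/2}$, keeping the same names. Now $|\Omega|=\theta^2tk$ and $\mu|U|\leq\mu\theta^2A_0k$, where we use that $\mu=0$ if $\delta=\delta_*$. The Robin parameter becomes $\epsilon=\alpha_k/s\to0$. We claim that $\lambda_k(U,\epsilon)\geq\epsilon h_1$ for large $k$, uniformly in $U$.

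Suppose not, and take a grid of squares of large fixed side $R$ whose lines meet $\partial U$ in zero length. Then $\sum_Qq_Q$ is negative definite on a $k$-dimensional space of smooth functions. If $m_Q$ is the negative index of $q_Q$ on this space, we have $k\leq\sum m_Q$.

Consider $m$ sets given by Lemma~\ref{lem:spectral}. By the relative isoperimetric inequality in a square, their areas are bounded below independently of $R\geq1$. Those with $P(F_j)\geq h|F_j|$ occupy a length at least $(h-h_2)|F_j|$ of $\partial Q$, so there are at most $CR$ of them. Lemma~\ref{lem:count}, applied to the others, gives
\[
 (t+\mu A_0)\,m\leq R^2+\mu|U\cap Q|+CR ,
\]
with $C$ independent of $R$, $U$ and $k$. This inequality fails for some $m_0=m_0(R)$. Taking $m=\min\{m_Q,m_0\}$ shows that it holds for $m=m_Q$ once $k$ is large.

Since $|\partial\Omega|=0$, the squares meeting $\Omega$ have total area $(1+o(1))\theta^2tk$. Summing over them, we obtain
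\[
 (t+\mu A_0)k\leq(1+o(1))(1+C/R)\,\theta^2(t+\mu A_0)k ,
\]
which is false if $R$ and then $k$ are large. This proves the claim.

In the original scale the claim reads $\Lambda_k\geq\alpha_kh_1\theta(tk/|\Omega|)^{1/2}$. Since $h\sqrt t=\PP(\delta)/\sqrt\delta$, it remains to let $h_1\to h$ and $\theta\to1$.

If $\delta\leq\pi/\sqrt{12}$, dilate instead by $\theta(\pi k/A)^{1/2}$ and take $h=2$. The same argument applies, with Lemma~\ref{lem:count} replaced by the bound $\pi m\leq\sum|F_j|$, which follows from the isoperimetric inequality. \qed

\appendix

\section{Closed curves made of circular arcs}

Let $\Gamma$ be a closed curve, not necessarily simple, made of at most $N\geq1$ circular arcs or segments, none of them a full circle. Let $L$ be its length and $S$ its signed area. An arc $e$ has length $\ell_e$, chord length $c_e$, and signed area $x_e$ between it and its chord. With $X=\sum x_e$, the polygon of chords has signed area $S-X$. Put
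\[
 I=\frac{L^2}{4\pi}-S,\qquad e_1=e_2=1,\qquad e_N=1-\frac{\pi}{N\tan(\pi/N)}\quad(N\geq3).
\]

\subsection{Isoperimetric bounds}
We use the classical inequalities for signed area~\cite{bla}. A closed curve of length $\ell$ encloses at most $\ell^2/(4\pi)$. A closed polygon of length $\ell$ with at most $N$ sides encloses at most $(1-e_N)\ell^2/(4\pi)$. Doubling a path of length $\ell$ shows that the signed area between it and its chord is at most $\ell^2/(2\pi)$ in absolute value.

Reflecting each arc with $x_e<0$ in its chord gives the first of the following bounds, and the polygon inequality gives the second:
\begin{equation}\label{eq:basic}
 I\geq2\sum_e(x_e)_-,\qquad g:=X+I-\frac{e_NL^2}{4\pi}\geq0 .
\end{equation}

\begin{lemma}\label{lem:gain}
If $N\geq6$ and $g<L^2/10$, then $g\geq7X^2/L^2$.
\end{lemma}

\begin{proof}
Take $L=1$ and suppose that $g<7X^2$. By~\eqref{eq:basic}, $|X|\leq X+I\leq g+0.00741$. Thus $|X|<0.108$ and $7X^2-|X|+0.00741>0$, which force $|X|<0.0079$ and $g<0.00044$. The polygon of chords then has signed area
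\[
 \frac{1-e_N}{4\pi}-g>0.0717>\frac{(2/3)^2}{2\pi}.
\]
This area is at most $(1-\ell_e)^2/(2\pi)$ for each $e$, so all $\ell_e<1/3$.

Parametrise an arc by arclength as $(y_1(s),y_2(s))$, with its chord horizontal. Then $|x_e|=|\int(y_1(s)-y_1(\ell_e/2))y_2'(s)\,ds|$ and $\int(y_2')^2\leq\ell_e-c_e^2/\ell_e$. The Cauchy--Schwarz inequality gives $12x_e^2\leq\ell_e^2(\ell_e^2-c_e^2)$. With $C=\sum c_e$, a second application gives
\[
 108X^2\leq\Big(\sum\sqrt{(\ell_e-c_e)(\ell_e+c_e)}\Big)^2\leq1-C^2 .
\]
By the polygon inequality, $g\geq(1-C^2)/(4t)\geq7X^2$, a contradiction.
\end{proof}

\subsection{The main inequality}
For $M=v=1$, the next result is a variant of Hales' hexagonal isoperimetric inequality~\cite{hales} with different constants.

\begin{proposition}\label{prop:core}
Let $M\geq1$ and $v\leq M$, and put
\[
 \bar v=\max\{v,-\tfrac12\},\qquad z=L-2\pi v,\qquad\Delta=z-2d,\qquad b=2d+\frac{N-6}{20}-a_N\bar v .
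\]
If $I\leq z^2/(4\pi)+d+M\Delta$, then
\[
 \sum_e[x_e]_{M^2}+b+M\Delta\geq0 .
\]
\end{proposition}

\begin{proof}
Write the sum as $T^+-T^-$, separating positive and negative terms. Suppose, for a contradiction, that $T^->T^++b+M\Delta$. Since $2T^-\leq I$, the hypothesis gives
\begin{equation}\label{eq:L1}
 2T^++2b+M\Delta<\frac{z^2}{4\pi}+d .
\end{equation}
The quantity $b$ increases with $N$, because $1/20+\beta\bar v>0$. Its value at $N=1$ shows that $b\geq0.395-0.981M$.

\smallskip
1. \emph{Preliminary bounds.} The convex function $z^2/(4\pi)+d+M(z-2d)$ is negative at $z=-2\pi M$ and at $z=0.31$. As $I\geq0$ and $z\geq-2\pi M$, we must have $z>0.31$.

Next, $|x_e|\leq\ell_e^2/(2\pi)$ implies $T^-\leq ML/\sqrt{2\pi}$. Hence $\Delta-0.99<0.4(\Delta+2d+2\pi M)$, so $\Delta<6.3M$. If $\Delta\geq0$, the right-hand side of~\eqref{eq:L1} is therefore at most $0.356+0.61M\Delta$, and
\[
 2T^++2b+0.39M\Delta<0.356 .
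\]
If $\Delta<0$, then $M|\Delta|\leq z^2/(4\pi)+d<0.356$. In either case we conclude that
\[
 \Delta<5.1\qquad\text{and}\qquad T^++b<0.356 .
\]
Thus $T^+<M^2$, so no positive $x_e$ has been truncated, and $X+b+M\Delta<0$. Also $v>0$, since otherwise $b\geq0.395$, and $N\leq15$, since otherwise $b>1$. From now on we write $a=a_N>0$.

If $N\geq6$, then $\Delta<2a$. Indeed, for $\Delta\geq2a$, inequality~\eqref{eq:L1} and $v\leq M$ would give $\Delta-2a+3d<(\Delta+2d)^2/(4\pi)$. This fails at $\Delta=2a$ and at $\Delta=5.1$, and by convexity it fails in between.

\smallskip
2. \emph{Completing squares.} Put $\zeta=z-a=\Delta+(N-6)\beta$, $\ l=L-a/e_N$, and
\[
 m_N=d+\frac{N-6}{20}-\frac{a^2(1-e_N)}{4\pi e_N}.
\]
Substituting $v=(L-z)/(2\pi)$, we find
\begin{gather}
 b=2m_N-\frac{N-6}{20}+\frac a{2\pi}(\zeta-l),\label{eq:b}\\
 D:=\frac{z^2}{4\pi}+d-b-X-I=\frac{\zeta^2}{4\pi}-\frac{e_Nl^2}{4\pi}-m_N-g .\label{eq:D}
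\end{gather}
The hypothesis and Step 1 give
\begin{equation}\label{eq:sandwich}
 -D\leq X+b+M\Delta<0 ,
\end{equation}
so $D>0$. To four decimal places, the constants are as follows; $m_6$ is exactly zero.
\begin{center}\small
\begin{tabular}{c|ccccccccc}
$N$&1&2&3&4&5&6&7&8&9\\\hline
$a_N$&.9802&.9131&.8461&.7791&.7120&.6450&.5780&.5110&.4439\\
$e_N$&1&1&.3954&.2146&.1352&.0931&.0681&.0519&.0409\\
$m_N$&.0725&.1225&.0854&.0457&.0144&0&.0085&.0433&.1052
\end{tabular}
\end{center}
For $10\leq N\leq15$, the bounds $\tan y\geq y+y^3/3$ and $Na_N\leq3.77$ give
\[
 m_N\geq d+\frac15-\frac{3(Na_N)^2}{4\pi^3}>0.17 .
\]

\smallskip
3. \emph{The case $N\geq9$.} Here $D>0$ forces $|\zeta|>1.14$. Step 1, however, gives $-a<\zeta<a+2d<1.1$.

\smallskip
4. \emph{The case $N\leq5$.} The table shows that $\sqrt{4\pi m_N}>\max\{0.42,\,a-0.31\}$. Since $\zeta>0.31-a$, the inequality $D>0$ implies $\zeta>0.42$ and $l<\zeta/\sqrt{e_N}$. Also $\zeta<\Delta<5.1$. Inserting~\eqref{eq:b} into~\eqref{eq:L1}, we obtain
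\begin{align*}
 0&>4m_N+(6-N)\Big(\frac1{10}+\beta\Big)-\frac{a^2}{4\pi}-d+\Big(1+\frac a{2\pi}-\frac a{\pi\sqrt{e_N}}\Big)\zeta-\frac{\zeta^2}{4\pi}\\
 &\geq-0.18+0.49\,\zeta-\frac{\zeta^2}{4\pi}.
\end{align*}
The last expression is concave, and positive at $0.42$ and at $5.1$. This is a contradiction.

\smallskip
5. \emph{The case $6\leq N\leq8$.} Now $-0.336<\zeta<1.3$, and $g<\zeta^2/(4\pi)<z^2/10<L^2/10$. Lemma~\ref{lem:gain} and~\eqref{eq:D} give
\begin{equation}\label{eq:ellipse}
 \frac{7X^2}{L^2}+\frac{e_Nl^2}{4\pi}+m_N<\frac{\zeta^2}{4\pi}.
\end{equation}
Put $K=M+a/(2\pi)>1.08$ and $y=(N-6)(\beta M+1/20)-2m_N$. From the table and the bounds above,
\[
 y^2\leq1.2\,m_NK^2,\qquad\frac{a^2}{\pi e_N}\leq1.4K^2,\qquad L\leq2\pi K+\zeta\leq7.5K .
\]
By~\eqref{eq:b}, we have $X+b+M\Delta=Y+K\zeta$, where $Y=X-al/(2\pi)-y$. If $\zeta<0$, then $D\leq0.03|\zeta|$. For either sign of $\zeta$, \eqref{eq:sandwich} therefore gives $|Y|\geq0.97K|\zeta|$. On the other hand, \eqref{eq:ellipse} and the Cauchy--Schwarz inequality yield
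\[
 Y^2\leq\frac{\zeta^2}{4\pi}\Big(\frac{L^2}7+\frac{a^2}{\pi e_N}+1.2K^2\Big)\leq\frac{10.7}{4\pi}K^2\zeta^2\leq0.86\,K^2\zeta^2 .
\]
Since $\zeta\neq0$ by~\eqref{eq:ellipse}, and $0.86<0.97^2$, this final contradiction completes the proof.
\end{proof}

\end{document}
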